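# Singular continuous spectrum is generic without reflection symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a quasi-periodic Schrödinger operator on $\mathbb Z$ has no eigenvalues for a dense $G_\delta$ of phases in three cases: analytic potentials with one irrational frequency, trigonometric polynomials with any number of Diophantine frequencies, and continuous potentials with nowhere dense spectrum. The potential need not be even.

Localization theorems for smooth quasi-periodic operators usually discard a null set of phases. For even potentials this cannot be avoided. By Theorem 6 of del Rio, Jitomirskaya, Makarov, and Simon [7], proved in [23], an even almost-periodic potential gives no eigenvalues on a dense $G_\delta$ in its hull. The proof compares an eigenfunction with its mirror image, so it says nothing once the symmetry is broken.

The purpose of this paper is to remove the evenness hypothesis for the standard quasi-periodic models on $\mathbb Z$. The main result is Theorem 3. Some hypothesis must remain, since there are limit-periodic potentials with pure point spectrum throughout the hull [26, 6].

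The reflection argument has been carried over to subshifts [20] and sharpened quantitatively [22, 25]. The other classical method uses near repetitions of the potential [15] and applies to Liouville frequencies or to generic continuous sampling functions [1]. We know of no earlier result of the present kind for a prescribed analytic function without a center of symmetry, at a Diophantine frequency and with positive Lyapunov exponent. Our use of category follows [28] and the work on rank-one perturbations [8, 16].

Let $T$ be a minimal homeomorphism of an infinite compact metric space $\Omega$, let $f:\Omega\to\mathbb R$ be continuous, and define on $\ell^2(\mathbb Z)$
$$(H_\omega u)(n)=u(n+1)+u(n-1)+f(T^n\omega)u(n).$$
Write $\Sigma$ for the common spectrum of these operators and $\mathcal C$ for the set of $\omega$ such that $H_\omega$ has no eigenvalues. We begin with a general alternative.

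**Theorem 1.** *Either $\mathcal C$ is a dense $G_\delta$, or there are a nonempty open set $U\subset\Omega$, a continuous function $E:U\to\mathbb R$, a finitely supported real unit vector $\varphi$, and a constant $C$ such that:*

*(i) for each $\omega\in U$ there is a real $\psi_\omega$ with $H_\omega\psi_\omega=E(\omega)\psi_\omega$ and $\|\psi_\omega-\varphi\|\le 1/10$;*

*(ii) $|E(T^n\omega)-E(\omega)|\ge e^{-C|n|}$ whenever $n\ne0$ and $\omega,T^n\omega\in U$.*

*Remarks.* 1. That $\mathcal C$ is a $G_\delta$ is due to Simon [28]. Part (ii) is a Wronskian estimate of a familiar type; compare [10, Lemma 4.1].

2. This recovers the discrete case of [7, Theorem 6(a)]. If the potential at $\omega_0$ is even, choose a large $m$ with $\omega=T^m\omega_0\in U$. Eigenvalues are simple, so $|\psi_\omega|$ is symmetric about $-m$, which contradicts (i).

From now on, except in the proof of Theorem 1, $\Omega=\mathbb T^d=\mathbb R^d/\mathbb Z^d$ and $T\theta=\theta+\alpha$, with $1,\alpha_1,\dots,\alpha_d$ rationally independent. Let $L$ denote the Lyapunov exponent, as a function of the energy. On a torus the second alternative is very rigid.

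**Theorem 2.** *Let $f$ be continuous on $\mathbb T^d$, and suppose $\mathcal C$ is not dense. Then $U$ may be taken to be a ball on which*
$$E(\theta)=F(\ell(\theta)),$$
*where $\ell$ is a nonzero linear form and $F$ is continuous and strictly increasing. The open interval $E(U)$ lies in $\Sigma$, and $L>0$ on a dense subset of it. In particular, if $\Sigma$ is nowhere dense, then $\mathcal C$ is a dense $G_\delta$.*

*Remarks.* 1. No smoothness or Diophantine condition is assumed. The last assertion applies, for instance, to the asymmetric cosine-like potentials of [9].

2. For $d\ge2$, there can be intervals of spectrum on which $L>0$ [14], so the last assertion is not enough. We shall use instead the fact that $E$ is constant along hyperplanes.

The two theorems above are elementary. Excluding the second alternative takes more work. Call $\alpha$ *Diophantine* if $\operatorname{dist}(k\cdot\alpha,\mathbb Z)\ge c|k|^{-\tau}$ for some $c,\tau>0$ and all nonzero $k\in\mathbb Z^d$.

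**Theorem 3.** *Suppose that either*

*(a) $d=1$, $\alpha$ is irrational, and $f$ is real analytic; or*

*(b) $d$ is arbitrary, $\alpha$ is Diophantine, and $f$ is a real trigonometric polynomial.*

*Then $\mathcal C$ is a dense $G_\delta$. For $\theta\in\mathcal C$, the spectrum of $H_\theta$ in $\{L>0\}$ is purely singular continuous. If one operator of the family has no absolutely continuous spectrum, then the whole spectrum of $H_\theta$ is purely singular continuous for $\theta\in\mathcal C$.*

*Remarks.* 1. There is no condition on the size of $f$, and no $f$-dependent set of frequencies is removed.

2. Case (a) combines Theorem 2 with the following theorem from the recent preprint of Ge, Jitomirskaya, and You [12, Theorem 1.1]: *for nonconstant real analytic $f$ on $\mathbb T$ and irrational $\alpha$, the set $\Sigma\cap\overline{\{L>0\}}$ is empty or a Cantor set.* One can use [18] instead for Diophantine $\alpha$, or [13] for almost every $\alpha$. Case (b) does not use these results unless $f$ reduces to a function of one variable.

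3. We do not treat operators on $\mathbb R$. For $d\ge2$ we leave open general analytic $f$ and non-Diophantine $\alpha$. We do not know whether $\mathcal C$ can fail to be dense for a continuous function on a torus.

*Example.* Let
$$f(\theta)=\lambda\bigl(\cos2\pi\theta_1+\cos2\pi\theta_2+\sin2\pi(\theta_1+\theta_2)\bigr),\qquad\lambda>2.$$
No translate of $f$ has only real Fourier coefficients, so none is even. Herman's bound [19] gives $L\ge\log(\lambda/2)>0$, and the spectrum is pure point for almost every $(\alpha,\theta)$ by [4] and [2, Chapter 10]. By Theorem 3, for every Diophantine $\alpha$ it is purely singular continuous for a dense $G_\delta$ of $\theta$.

We turn to the proofs. The letters $c$ and $C$ denote positive constants that may change from line to line.

**Proof of Theorem 1.** Let $\varphi$ range over a countable set of finitely supported vectors that is dense in the real unit sphere of $\ell^2(\mathbb Z)$. Let $K_\varphi$ be the set of pairs $(\omega,E)$ such that $H_\omega\psi=E\psi$ for some real $\psi$ with $\|\psi-\varphi\|\le1/10$. These energies are bounded, the ball is weakly compact, and the equation passes to pointwise limits. Hence $K_\varphi$ is compact.

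Any two vectors in the ball have inner product at least $3/4$, so they cannot belong to different eigenvalues of one $H_\omega$. Thus $K_\varphi$ is the graph of a continuous function $E$ on a compact set $Z_\varphi\subset\Omega$. Since $\Omega\setminus\mathcal C=\bigcup_\varphi Z_\varphi$, the set $\mathcal C$ is a $G_\delta$. If it is not dense, then by Baire's theorem some $Z_\varphi$ contains a nonempty open set $U$. This gives (i).

Let $\varphi$ be supported in $[-r,r]$. Each $\psi_\omega$ has norm at least $9/10$ there, so the difference equation gives
$$|\psi_\omega(0)|^2+|\psi_\omega(-1)|^2\ge c\qquad(\omega\in U).\tag{1}$$
As $T$ has no periodic points, we may shrink $U$ so that $U\cap T^{-n}U=\emptyset$ for $0<|n|\le2r$.

Suppose $\omega,T^n\omega\in U$ with $n\neq0$. Then $\psi=\psi_\omega$ and $\psi'=\psi_{T^n\omega}(\cdot-n)$ are eigenvectors of $H_\omega$ whose eigenvalues differ by $\eta=|E(T^n\omega)-E(\omega)|$. Summing the increments of their Wronskian from $-\infty$ gives
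$$|\psi(0)\psi'(-1)-\psi(-1)\psi'(0)|\le\eta\|\psi\|\|\psi'\|\le2\eta.$$
By (1), there is a real $b$ such that $\chi=\psi'-b\psi$ satisfies $|\chi(0)|+|\chi(-1)|\le C\eta$. Also $\|(H_\omega-E(\omega))\chi\|_\infty\le2\eta$. Iterating the equation, we get $\|\chi\|_{\ell^2(I)}\le\eta e^{C|n|}$ on $I=[-2|n|,2|n|]$.

On the other hand, $\varphi$ and $\varphi(\cdot-n)$ have disjoint supports inside $I$, so
$$\|\chi\|_{\ell^2(I)}\ge\sqrt{1+b^2}-\frac{1+|b|}{10}\ge\frac12.$$
This proves (ii). ∎

**Proof of Theorem 2.** Shrink $U$ to an open ball of radius less than $1/4$, and lift it to $\mathbb R^d$. For $h\in\mathbb R^d$, define $\Delta_h(\theta)=E(\theta+h)-E(\theta)$ on the convex set $U\cap(U-h)$.

If $h$ is a nonzero element of the dense group $\mathbb Z\alpha+\mathbb Z^d$, then $\Delta_h$ has no zeros, by (ii). It therefore has constant sign. The set of $h$ for which $\Delta_h$ takes both positive and negative values is open, so it must be empty. We also see that $E$ is not constant on any nonempty open set.

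Suppose $\Delta_h$ is positive somewhere. By subdividing a segment, we see that each $\Delta_{h/m}$, $m\in\mathbb N$, is positive somewhere, and hence nonnegative everywhere. So $\Delta_{th}\ge0$ for rational $t>0$, and by continuity for all $t>0$. It follows that for every $h$, the function $E$ is nondecreasing throughout $U$ in at least one of the directions $\pm h$.

Thus the closed convex cone
$$P=\{h:\ h\cdot\nabla E\ge0\text{ as a distribution on }U\}$$
satisfies $P\cup(-P)=\mathbb R^d$. Since $E$ is not constant, $P\ne\mathbb R^d$, and so $P\subset\{\ell\ge0\}$ for some linear $\ell\ne0$. If $\ell(h)>0$, then $-h\notin P$, so $h\in P$. Hence $P=\{\ell\ge0\}$. This gives $E=F\circ\ell$ with $F$ continuous and nondecreasing. As $F$ is constant on no interval, it is strictly increasing.

The interval $E(U)$ consists of eigenvalues, so it lies in $\Sigma$. Kotani's theorem [27] states that if $L=0$ on an open interval $J$, then $H_\theta$ is purely absolutely continuous on $J$ for almost every $\theta$. This is impossible for $J\subset E(U)$, because every $\theta$ in the nonempty open set $E^{-1}(J)$ gives an eigenvalue in $J$. ∎

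**Proof of Theorem 3.** In both cases $L$ is continuous [5, 3]. The absolutely continuous spectrum is independent of $\theta$ [24] and is contained in the closed set $\{L=0\}$ (see [27]). So it suffices to prove that $\mathcal C$ is dense. This is trivial for constant $f$.

In case (a), if $\mathcal C$ were not dense, Theorem 2 and the continuity of $L$ would give an interval in $\Sigma\cap\{L>0\}$. This contradicts the theorem of [12] quoted above.

For case (b), let $S\subset\mathbb Z^d$ be the support of $\hat f$, and let $k_1,\dots,k_{d'}$ be a basis of the group that $S$ generates. Then $f$ factors through the open continuous surjection $\theta\mapsto(k_i\cdot\theta)_i$ onto $\mathbb T^{d'}$. The image of $\alpha$ is Diophantine, and preimages of dense sets are dense. In view of (a), we may therefore assume that $d\ge2$ and that $S$ spans $\mathbb R^d$.

Suppose that $\mathcal C$ is not dense. By Theorem 2, an eigenvalue stays constant on a piece of a hyperplane. As in Thomas's exclusion of flat bands [29], we shall get a contradiction at large imaginary phases. The eigenvalue is not isolated, so analytic perturbation theory is unavailable. We replace it by a zero–one law for the growth of transfer matrices, in the spirit of Gonchar's quasianalyticity for functions with fast rational approximation.

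Take $U,E,\ell$ from Theorem 2, and put $W=\ker\ell$ and $W_{\mathbb C}=W+iW$. After permuting coordinates and rescaling $\ell$, we may assume $\ell(\mathbf e_1)=1$ for the first basis vector $\mathbf e_1$.

The set of $\theta\in U$ with $L(E(\theta))>0$ is open and nonempty. By the ergodic theorem, it contains a point $\theta_0$ such that
$$\frac1{2n}\sum_{j=-n}^{n-1}\log|g(\theta_0+j\alpha)|\longrightarrow\int_{\mathbb T^d}\log|g|>-\infty\tag{2}$$
for each of the finitely many nonzero $g$ obtained by keeping some of the Fourier terms of $f$. Put $E_0=E(\theta_0)$. Fix $r_0>0$ so that $\theta_0+\gamma$ and $\theta_0+\ell(\gamma)\mathbf e_1$ lie in $U$ whenever $|\gamma|<r_0$.

For complex $\theta$ define
$$A(\theta)=\begin{pmatrix}E_0-f(\theta)&-1\\1&0\end{pmatrix},\qquad A_n(\theta)=A(\theta+(n-1)\alpha)\cdots A(\theta),$$
with $A_0=I$ and $A_{-n}(\theta)=A_n(\theta-n\alpha)^{-1}$. For $y\in W$ let
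$$\Lambda(y)=\lim_{n\to\infty}\frac1n\int_{\mathbb T^d}\log\|A_n(\theta+iy)\|\,d\theta.$$
This function is convex, by plurisubharmonicity, and even, since $f$ is real. So it is locally Lipschitz, and $\Lambda(y)\ge\Lambda(0)=L(E_0)>0$. Unique ergodicity gives the uniform upper bound [11]
$$\limsup_{n\to\infty}\ \max_{\theta\in\mathbb T^d}\frac1n\log\|A_n(\theta+iy)\|\le\Lambda(y).\tag{3}$$

*Step 1: Large deviations.* For each $y\in W$ and $\varepsilon>0$ there is $\sigma>0$ such that, for large $n$,
$$\bigl|\{\theta\in\mathbb T^d:\|A_n(\theta+iy)\|<e^{n(\Lambda(y)-\varepsilon)}\}\bigr|\le e^{-n^\sigma}.\tag{4}$$
Estimates of this kind go back to [4]. We include a proof because our matrices are complex.

Let $u(\theta)=n^{-1}\log\|A_n(\theta+iy)\|$ and $u^*=\max_{\mathbb T^d}u$. By subadditivity, $u^*\ge\Lambda(y)$. The three-lines theorem gives $u(\theta+i\eta)\le u^*+C|\eta|$ for real $\theta,\eta$ with $|\eta|\le1$. Also $|u(\theta+\alpha)-u(\theta)|\le C/n$.

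By the Diophantine condition, orbit segments of length $\sqrt n$ are $\beta$-dense, where $\beta=n^{-c}$ and $c\le1/2$. So $\mathbb T^d$ is covered by at most $n$ balls of radius $\beta$ at whose centers $u\ge u^*-C\beta$. For such a center $\theta'$ and a real unit vector $\mathbf e$, the subharmonic function
$$\zeta\mapsto\beta^{-1}\bigl(u(\theta'+\beta\zeta\mathbf e)-u^*\bigr)$$
is at most $C$ for $|\zeta|\le10$ and at least $-C$ at $0$. By Cartan's estimate, the subset of $[-1,1]$ where it is below $-\varepsilon/\beta$ has length at most $Ce^{-c\varepsilon/\beta}$. Integrating in polar coordinates and summing over the balls gives (4).

*Step 2: A choice of scales.* For large $N$ put
$$\delta(N)=\min\{|\ell(\gamma)|:\ \gamma=n\alpha+m,\ 0<|n|\le2N,\ m\in\mathbb Z^d,\ |\gamma|<r_0\}.$$
We claim that there are integers $N_k\to\infty$ with
$$\delta(N_k)\ge\exp(-N_k^{1/k}).\tag{5}$$

The identity
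$$(E(\theta)-E(\theta'))\langle\psi_\theta,\psi_{\theta'}\rangle=\langle(H_\theta-H_{\theta'})\psi_\theta,\psi_{\theta'}\rangle$$
shows that $E$ is Lipschitz. For $\gamma$ as in the definition of $\delta(N)$, Theorem 1(ii) gives
$$e^{-C|n|}\le|E(\theta_0+\gamma)-E_0|=|E(\theta_0+\ell(\gamma)\mathbf e_1)-E_0|\le C|\ell(\gamma)|.$$
Hence $\delta(N)\ge e^{-CN}$.

If the claim fails, there is $s\in(0,1]$ such that $\delta(N)<e^{-N^s}$ for all large $N$. Fix an integer $p\ge2/s$. For a large integer $M$ and $0\le i\le d+1$, put $M_i=M^{p^i}$, and let $\gamma_i=n_i\alpha+m_i$ attain $\delta(M_i)$.

The $d+2$ vectors $(n_i,m_i)\in\mathbb Z^{d+1}$ have size $O(M_{d+1})$. By Cramer's rule, they satisfy a nontrivial integer relation with coefficients $|c_i|\le M^C$. Then $\sum c_i\ell(\gamma_i)=0$. If $i$ is the first index with $c_i\ne0$, we obtain
$$e^{-CM_i}\le|\ell(\gamma_i)|\le\sum_{j>i}|c_j|\,|\ell(\gamma_j)|\le(d+1)M^Ce^{-M_i^2}.$$
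This is false for large $M$, and (5) follows.

*Step 3: A scaling limit.* For $z=x+iy\in W_{\mathbb C}$ and integers $j,j'$, let
$$D_z(j,j')=\log\|A_{j'}(\theta_0+z)A_j(\theta_0+z)^{-1}\|=\log\|A_{j'-j}(\theta_0+z+j\alpha)\|.$$
This is nonnegative and plurisubharmonic in $z$, and it is at most $C|j-j'|$ on compact sets. It is also half the distance between the points $A_j^{-1}o$ and $A_{j'}^{-1}o$ of hyperbolic space $SL(2,\mathbb C)/SU(2)$, where $o$ is the base point. So $D_z$ is a pseudometric that satisfies Gromov's four-point inequality [17] with a universal additive error.

We use the following standard facts [21, §3.2]. A locally uniformly bounded sequence of subharmonic functions has a subsequence converging in $L^1_{\rm loc}$ and almost everywhere. Its limit agrees almost everywhere with a subharmonic function, and so lies in $W^{1,1}_{\rm loc}$.

After passing to a subsequence of the $N_k$, which preserves (5), the limit
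$$\rho_z(a,b)=\lim_{k\to\infty}N_k^{-1}D_z(\lfloor aN_k\rfloor,\lfloor bN_k\rfloor)$$
exists for all rational $a,b\in[-1,1]$ and all $z$ outside a null set. By the Lipschitz bound, it then exists for all real $a,b\in[-1,1]$. The additive error disappears in the limit. Together with (3), this gives
$$\rho_z(a,b)\le\Lambda(y)|a-b|,\tag{6}$$
$$\rho_z(a_1,a_3)+\rho_z(a_2,a_4)\le\max\{\rho_z(a_1,a_2)+\rho_z(a_3,a_4),\ \rho_z(a_1,a_4)+\rho_z(a_2,a_3)\}\tag{7}$$
for all points of $[-1,1]$.

For fixed $z$, call $[a,b]$ *straight* if equality holds in (6). By the triangle inequality, subintervals of straight intervals are straight. If $a_1<a_2<a_3<a_4$ and both $[a_1,a_3]$ and $[a_2,a_4]$ are straight, then so is $[a_1,a_4]$. Indeed, since $\Lambda(y)>0$, the first entry of the maximum in (7) is less than the left side, so the second entry is at least the left side.

Call a point of $(-1,1)$ a *corner* if it is interior to no straight interval. By the preceding paragraph, a compact subinterval of $(-1,1)$ that contains no corner is straight.

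*Step 4: For almost every $z$ there are finitely many corners.* We bound the number of resonances by a degree count, a device also used for one frequency in [18].

Fix a ball $Q\subset W$ and numbers $t\in(0,1)$, $\varepsilon>0$. Fix $y$ such that $\rho_{x+iy}$ exists for almost every $x$. In this step $C$ may depend on $Q$, but not on $t,\varepsilon,y,k$. Put $N=N_k$ and $n=\lfloor tN\rfloor$, and define, using the Hilbert–Schmidt norm,
$$X=\{\theta\in\mathbb T^d:\|A_n(\theta+iy)\|_{\rm HS}<e^{n(\Lambda(y)-\varepsilon)}\}.$$
By (4) and (5), $|X|/\delta(N)\to0$ as $k\to\infty$.

The square of this norm is a trigonometric polynomial in $\theta$ of degree at most $Cn$. So for $x\in W$, the set $X$ meets the circle $\theta_0+x+\mathbb R\mathbf e_1$ in at most $Cn$ arcs. Let $\mu(x)$ be their total length.

For $|j|\le N$, write the representative of $j\alpha$ in $[0,1)^d$ as $x_j+\tau_j\mathbf e_1$ with $x_j\in W$. Both $x_j$ and $\tau_j$ are bounded. Divide $[0,1)^d$ into a fixed number of cubes of diameter less than $r_0$. The numbers $\tau_j$ that come from any one cube are $\delta(N)$-separated. Therefore
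$$\#\{|j|\le N:\theta_0+x+\tau_j\mathbf e_1\in X\}\le C\bigl(n+\mu(x)/\delta(N)\bigr).$$
Integrate over a fixed ball $Q'\subset W$ containing every $Q+x_j$. Since $\int_{Q'}\mu\le C|X|$, we get for large $k$
$$\sum_{|j|\le N}\bigl|\{x\in Q:\theta_0+x+j\alpha\in X\}\bigr|\le Cn.\tag{8}$$

If $\rho_{x+iy}(a,a+t)<(\Lambda(y)-\varepsilon)t$, then $\theta_0+x+\lfloor aN\rfloor\alpha\in X$ for all large $k$. By (8) and Fatou's lemma, the set of such pairs $(x,a)\in Q\times[-1,1-t]$ has measure at most $Ct$. Now let $\varepsilon\to0$. Writing
$$m_z(t)=\bigl|\{a\in[-1,1-t]:[a,a+t]\text{ is not straight}\}\bigr|,$$
we find that $\int_Qm_{x+iy}(t)\,dx\le Ct$. A second use of Fatou's lemma, along integers $q$, gives $\liminf_{q\to\infty}q\,m_z(1/q)<\infty$ for almost every $z$.

If $b$ is a corner and $t$ is small, then $[a,a+t]$ fails to be straight for every $a\in(b-t,b)$. Thus $p$ distinct corners force $m_z(t)\ge pt$ for all small $t$. So the number of corners is finite for almost every $z$.

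*Step 5: The zero–one law.* By Steps 3 and 4 and continuity, for almost every $z$ there is $t_0>0$ such that $[0,t_0]$ and $[-t_0,0]$ are straight. Put
$$(a|b)=\tfrac12\bigl(\rho_z(0,a)+\rho_z(0,b)-\rho_z(a,b)\bigr)\ge0.$$
Inequality (7) implies $(a|a')\ge\min\{(a|b),(b|a')\}$. For $0<t\le t_0$ we have $(t|t_0)=(-t|-t_0)=\Lambda(y)t$.

If $(t_0|-t_0)=0$, then $[-t_0,t_0]$ is straight. Otherwise, for small $t$,
$$\Lambda(y)t-\tfrac12\rho_z(-t,t)=(t|-t)\ge\min\{\Lambda(y)t,\ (t_0|-t_0)\}=\Lambda(y)t,$$
so that $\rho_z(-t,t)=0$. Consequently
$$v(z)=\lim_{t\downarrow0}\frac{\rho_z(-t,t)}{2t}$$
exists almost everywhere and equals either $0$ or $\Lambda(y)$.

Put $v_n(z)=D_z(-n,n)/(2n)$. Dominated convergence and a diagonal argument give $n_i\to\infty$ with $v_{n_i}\to v$ in $L^1_{\rm loc}(W_{\mathbb C})$. Hence $v\in W^{1,1}_{\rm loc}$. Since $\Lambda$ is positive and locally Lipschitz, $v/\Lambda$ is also in $W^{1,1}_{\rm loc}$. It takes only the values $0$ and $1$, so its gradient vanishes almost everywhere, and it is constant. Thus either $v=\Lambda$ almost everywhere on $W_{\mathbb C}$, or $v=0$ almost everywhere on $W_{\mathbb C}$.

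*Step 6: The eigenvectors rule out $v=\Lambda$.* For $x\in W$ with $|x|<r_0$, the operator $H_{\theta_0+x}$ has the eigenvector $\psi=\psi_{\theta_0+x}$ at energy $E_0$. Let $R$ be the rotation whose first column is the normalization of $(\psi(0),\psi(-1))$.

By (1), the first columns of the matrices $A_{\pm n}(\theta_0+x)R$ are bounded uniformly in $n$ and $x$. These matrices have determinant one. So each entry of $(A_nR)(A_{-n}R)^{-1}$ is a difference of two products, and each product has one factor from a first column. Hence
$$\|A_nA_{-n}^{-1}\|\le C(\|A_n\|+\|A_{-n}\|).$$
By (3), $v_n(x)\le\Lambda(0)/2+o(1)$ uniformly in these $x$.

For $|x|<r_0/2$ and small $y\ne0$, apply the two-constants theorem to $\zeta\mapsto v_n(x+\zeta y/|y|)$ on the upper half-disc of radius $r_0/2$. The function is at most $C$ on the semicircle, whose harmonic measure at $i|y|$ is at most $C|y|$. Therefore
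$$v_n(x+iy)\le\tfrac12\Lambda(0)+C|y|+o(1).$$
It follows that $v<\Lambda$ almost everywhere near $0$, and Step 5 gives $v=0$. As the $v_n$ are nonnegative and subharmonic, the sub-mean value inequality yields
$$v_{n_i}\to0\quad\text{uniformly on compact subsets of }W_{\mathbb C}.\tag{9}$$

*Step 7: Large imaginary phases contradict (9).* Suppose first that no nonzero integer vector is orthogonal to $W$. Choose $y\in W$ so that the numbers $k\cdot y$, $k\in S\cup\{0\}$, are distinct. For large $s$, a single Fourier term dominates, and $|E_0-f(\theta+isy)|\ge3$ for all real $\theta$. The solution with initial vector $(1,0)$ then at least doubles in modulus at each step. So $v_n(isy)\ge\log2$ for all $n$, contrary to (9).

Otherwise $W$ is a rational hyperplane. As $d\ge2$, it contains a nonzero $w\in\mathbb Z^d$. Since $S=-S$ spans $\mathbb R^d$, the integer $\kappa=\max_{k\in S}k\cdot w$ is positive, and
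$$g(\theta)=\sum_{k\cdot w=-\kappa}\hat f(k)e^{2\pi ik\cdot\theta}$$
is not identically zero.

We now use Herman's argument [19]. With $\xi=e^{2\pi i\zeta}$, the matrix $\xi^\kappa A(\theta+\zeta w)$ is a polynomial in $\xi$, and its value at $\xi=0$ is $\operatorname{diag}(-g(\theta),0)$. The maximum principle on $|\xi|\le e^{-2\pi s}$, applied to a product of $2n$ such matrices, gives
$$\max_{0\le t\le1}v_n((t+is)w)\ge2\pi\kappa s+\frac1{2n}\sum_{j=-n}^{n-1}\log|g(\theta_0+j\alpha)|.$$
For a sufficiently large fixed $s$, the right side has a positive limit by (2). This again contradicts (9). Hence $\mathcal C$ is dense. ∎

**References**

1. M. Boshernitzan and D. Damanik, *Generic continuous spectrum for ergodic Schrödinger operators*, Comm. Math. Phys. **283** (2008).
2. J. Bourgain, *Green's function estimates for lattice Schrödinger operators and applications*, Princeton Univ. Press, 2005.
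3. J. Bourgain, *Positivity and continuity of the Lyapounov exponent for shifts on $\mathbb T^d$ with arbitrary frequency vector and real analytic potential*, J. Anal. Math. **96** (2005).
4. J. Bourgain and M. Goldstein, *On nonperturbative localization with quasi-periodic potential*, Ann. of Math. **152** (2000).
5. J. Bourgain and S. Jitomirskaya, *Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential*, J. Statist. Phys. **108** (2002).
6. D. Damanik and Z. Gan, *Limit-periodic Schrödinger operators with uniformly localized eigenfunctions*, J. Anal. Math. **115** (2011).
7. R. del Rio, S. Jitomirskaya, N. Makarov, and B. Simon, *Singular continuous spectrum is generic*, Bull. Amer. Math. Soc. **31** (1994), 208–212.
8. R. del Rio, N. Makarov, and B. Simon, *Operators with singular continuous spectrum: II. Rank one operators*, Comm. Math. Phys. **165** (1994).
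9. Y. Forman and T. VandenBoom, *Localization and Cantor spectrum for quasiperiodic discrete Schrödinger operators with asymmetric, smooth, cosine-like sampling functions*, Mem. Amer. Math. Soc.
10. J. Fröhlich, T. Spencer, and P. Wittwer, *Localization for a class of one-dimensional quasi-periodic Schrödinger operators*, Comm. Math. Phys. **132** (1990).
11. A. Furman, *On the multiplicative ergodic theorem for uniquely ergodic systems*, Ann. Inst. H. Poincaré Probab. Statist. **33** (1997).
12. L. Ge, S. Jitomirskaya, and J. You, *The supercritical ten martini problem*, arXiv:2611.13068.
13. M. Goldstein and W. Schlag, *On resonances and the formation of gaps in the spectrum of quasi-periodic Schrödinger equations*, Ann. of Math. **173** (2011).
14. M. Goldstein, W. Schlag, and M. Voda, *On the spectrum of multi-frequency quasiperiodic Schrödinger operators with large coupling*, Invent. Math. **217** (2019).
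15. A. Gordon, *On the point spectrum of the one-dimensional Schrödinger operator*, Uspekhi Mat. Nauk **31** (1976).
16. A. Gordon, *Pure point spectrum under 1-parameter perturbations and instability of Anderson localization*, Comm. Math. Phys. **164** (1994).
17. M. Gromov, *Hyperbolic groups*, in Essays in Group Theory, Springer, 1987.
18. R. Han, W. Schlag, and F. Yang, *Cantor spectrum at a fixed Diophantine frequency*, arXiv:2611.31904.
19. M. Herman, *Une méthode pour minorer les exposants de Lyapounov et quelques exemples montrant le caractère local d'un théorème d'Arnold et de Moser sur le tore de dimension 2*, Comment. Math. Helv. **58** (1983).
20. A. Hof, O. Knill, and B. Simon, *Singular continuous spectrum for palindromic Schrödinger operators*, Comm. Math. Phys. **174** (1995).
21. L. Hörmander, *Notions of convexity*, Birkhäuser, 1994.
22. S. Jitomirskaya and W. Liu, *Universal reflective-hierarchical structure of quasiperiodic eigenfunctions and sharp spectral transition in phase*, J. Eur. Math. Soc. **26** (2024).
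23. S. Jitomirskaya and B. Simon, *Operators with singular continuous spectrum: III. Almost periodic Schrödinger operators*, Comm. Math. Phys. **165** (1994).
24. Y. Last and B. Simon, *Eigenfunctions, transfer matrices, and absolutely continuous spectrum of one-dimensional Schrödinger operators*, Invent. Math. **135** (1999).
25. W. Liu, *A doubled Gordon threshold for palindromic quasiperiodic Schrödinger operators*, arXiv:2607.24188.
26. J. Pöschel, *Examples of discrete Schrödinger operators with pure point spectrum*, Comm. Math. Phys. **88** (1983).
27. B. Simon, *Kotani theory for one dimensional stochastic Jacobi matrices*, Comm. Math. Phys. **89** (1983).
28. B. Simon, *Operators with singular continuous spectrum: I. General operators*, Ann. of Math. **141** (1995).
29. L. Thomas, *Time dependent approach to scattering from impurities in a crystal*, Comm. Math. Phys. **33** (1973).
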